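# The CR invariant sphere theorem in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify closed embeddable CR three-manifolds with nonnegative CR Yamabe constant and nonnegative total $Q'$-curvature. This proves the trichotomy proposed by Case and Yang. We also prove a sphere theorem under the sharp pointwise condition $R>2|A|$, with no embeddability assumption.

## 1. Introduction

Throughout, $M$ is a closed, connected, strictly pseudoconvex CR three-manifold with contact structure $\xi$ and CR Yamabe constant $Y$. A contact form $\theta$ has Webster curvature $R$ and torsion $A_{11}$, and $|A|=|A_{11}|$. If $M$ is embeddable, $\mathcal Q'$ denotes its total $Q'$-curvature. Normalizations are those of [CY].

Let $\mathbb H$ be the Heisenberg group, with flat contact form $\theta_{\mathbb H}$ and Korányi gauge $\varrho$. The *cylinder* is $\mathbb H\setminus\{0\}\cong\mathbb R\times S^2$ with the contact form $\theta_{\mathbb H}/\varrho^2$. Its automorphisms are generated by dilations, rotations and the CR inversion. Each of its compact quotients is finitely covered by a standard $S^1\times S^2$, meaning the quotient by a dilation composed with a rotation.

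By analogy with the conformal sphere theorem of Chang, Gursky and Yang [CGY], Case and Yang [CY, §1] proposed the following classification. It is our main result.

**Theorem A.** *Let $M$ be embeddable, with $Y\ge0$ and $\mathcal Q'\ge0$. Then exactly one of the following holds.*

1. *$(M,\xi)$ is contactomorphic to $(S^3/\Gamma,\xi_{\rm std})$ for a finite group $\Gamma\subset U(2)$ acting freely.*
2. *$M$ is CR equivalent to a compact quotient of the cylinder.*
3. *$M$ is CR equivalent to a compact quotient of the Heisenberg group.*

*In cases 2 and 3, $\mathcal Q'=0$.*

To our knowledge, the best previous results are the two theorems of [CY]. They give conclusion 3 when $Y=0$. They give conclusion 1 when $\mathcal Q'>0$ and *every finite cover* of $M$ is embeddable. That extra hypothesis already fails for the quotients of the Rossi spheres. It also presupposes that the covers are tight, which is the contact-topological content of conclusion 1. The borderline case $Y>0=\mathcal Q'$ was not treated. What is new in Theorem A is the whole case $Y>0$ under embeddability alone.

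**Theorem B.** *Suppose that $M$, embeddable or not, has a contact form with $R>2|A|$ everywhere. Then $M$ is diffeomorphic to a spherical space form, and the lift of $\xi$ to $S^3$ is homotopic to $\xi_{\rm std}$. If $\xi$ is tight, then conclusion 1 of Theorem A holds.*

The constant $2$ is optimal, since $R=2|A|$ on the cylinder. Earlier Myers theorems in the presence of torsion [Ru, ABR] involve derivatives of the torsion. The contact sphere theorems of [EKM, GH] assume pinched Riemannian sectional curvature.

We do not decide whether tightness is automatic in Theorem B. Nor do we extend the estimate $|\Gamma|\le16\pi^2/\mathcal Q'$ of [CY] beyond the universally embeddable case.

**Method.** Section 3 gives a Bochner formula for the operator $\Delta-i\sqrt3\,T$. For this coefficient the CR Paneitz term cancels, so the formula can be used on non-embeddable covers. It also applies to a sub-Riemannian limit of the Seiberg–Witten equations, and this identifies the contact structure in Section 4. There we use the contact monopole of Taubes [Ta] and Kronheimer–Mrowka [KM], and an adiabatic limit in the spirit of [Ni]. Section 5 passes from the integral hypothesis to a suitable contact form by convex duality. Section 6 treats equality.

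## 2. Conventions

Let $Z_1$ be a local unit frame of $T^{1,0}$, and let $T$ be the Reeb field. Subscripts $1,\bar1,0$ denote Tanaka–Webster derivatives, taken in the order written. We write $\nabla$ for the horizontal derivative, $\Delta u=u_{1\bar1}+u_{\bar11}$, and $B=iA_{11}$. For real $u$, $|\nabla u|^2=2|u_1|^2$. Integrals are taken against $\theta\wedge d\theta$, and $\|\cdot\|$ is the $L^2$ norm.

The spaces $W^{j,p}$ are Folland–Stein spaces, whose Sobolev embeddings are those of dimension four. In particular, a $W^{2,2}$ bound on $u$ bounds $\nabla u$ in $L^4$ and $e^{|u|}$ in every $L^p$, $p<\infty$. The spaces $H^s$ are ordinary Sobolev spaces. If $c\in\mathbb R$ is not an odd integer, then $\Delta+icT$ has the usual subelliptic Fredholm and regularity theory [FS, BG].

Let $L$ be a Hermitian line bundle with a unitary connection $d^L$. We use the commutation rules of [Lee], twisted by $L$. If $s$ is an $L$-valued function, $(1,0)$-form or $(0,1)$-form, and $n=0,1,-1$ respectively, then
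$$s_{1\bar1}-s_{\bar11}=is_0+(\varphi+nR)s.\tag{2.1}$$
For a section $F$ of $L$,
$$i(F_{01}-F_{10})=BF_{\bar1}+\bar\eta F,\qquad i(F_{0\bar1}-F_{\bar10})=-\bar BF_1+\eta F.$$
These rules define the curvature components $\varphi$ (which is real) and $\eta$ of $L$.

For an $L$-valued one-form $\alpha$, put
$$x=\alpha(Z_1),\quad y=\alpha(Z_{\bar1}),\quad\alpha_0=\alpha(T),\quad\mu=x_{\bar1},\quad\nu=y_1.$$
Up to constant factors, the components of $d^L\alpha$ are
$$G=\mu-\nu-i\alpha_0,\qquad U=i(\alpha_0)_1-ix_0-By,\qquad V=i(\alpha_0)_{\bar1}-iy_0+\bar Bx.$$
If $\alpha=d^LF$, then $(G,U,V)=(\varphi F,\bar\eta F,\eta F)$. Using (2.1) to eliminate $x_0$ and $y_0$ gives
$$\begin{aligned}x_{1\bar1}&=(\mu+i\alpha_0)_1+(R+\varphi)x-By-U,\\ y_{\bar11}&=(\nu-i\alpha_0)_{\bar1}+(R-\varphi)y-\bar Bx+V.\end{aligned}\tag{2.2}$$

The contact form $e^u\theta$ has volume form $e^{2u}\theta\wedge d\theta$, curvature $e^{-u}R_u$ and torsion norm $e^{-u}|B_u|$, where
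$$R_u=R-2\Delta u-|\nabla u|^2=e^{-u/2}(-4\Delta+R)e^{u/2},\qquad B_u=B-u_{11}+u_1^2.\tag{2.3}$$
In the frame $Z_1$, its connection replaces $x_1$ and $x_{\bar1}$ by
$$x_1-2u_1x\quad\text{and}\quad x_{\bar1}+u_{\bar1}x,\tag{2.4}$$
with the conjugate rules for $y$.

## 3. The Bochner formula

Fix the constants
$$k=1+\sqrt3,\qquad\kappa=2+\sqrt3.$$
They satisfy $\kappa+k=\sqrt3\,\kappa$ and $1+\kappa^2=4\kappa$.

**Definition.** A *critical form* is a nonzero smooth $L$-valued one-form $\alpha$ with $i\alpha_0=k\nu$, of one of the following types.

* **Type 0.** The connection is trivial and $d\alpha=0$.
* **Type I.** $\alpha=d^LF$, $\varphi=\sigma|F|^2$ and $\eta=\sigma k\bar Fy$, for a constant $\sigma>0$.
* **Type II.** The connection is trivial, $\operatorname{Re}\alpha=df$, $G=2rf$ and $V=\bar U=kry$, for a constant $r>0$.

A contact form on $M$ is *unobstructed* if no finite cover carries a critical form for it.

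Positive multiples of critical forms are critical. Put $v^2=|x|^2+\kappa^2|y|^2$.

**Proposition 3.1.** *Every critical form satisfies*
$$\int\Big(|x_1|^2+\kappa^2|y_{\bar1}|^2+Rv^2-4\kappa\operatorname{Re}(By\bar x)\Big)+I=0.\tag{3.1}$$
*Here $I=0$ in type 0, $I\ge c\sigma\int|F|^2v^2$ in type I, and $I\ge cr\int v^2$ in type II. Moreover,*
$$\int(R-2|A|)v^2+I\le0,\qquad\|G\|^2\le NI,\tag{3.2}$$
$$\|\nabla x\|^2+\kappa^2\|\nabla y\|^2\le N\int(|R|+|A|)v^2.\tag{3.3}$$
*The constants $c,N>0$ are universal.*

*Proof.* Pair the equations (2.2) with $x$ and $y$ respectively:
$$\int\big(|x_1|^2+(R+\varphi)|x|^2-By\bar x-U\bar x\big)=\int(\mu+k\nu)\bar\mu,\tag{3.4}$$
$$\int\big(|y_{\bar1}|^2+(R-\varphi)|y|^2-\bar Bx\bar y+V\bar y\big)=-\sqrt3\int|\nu|^2.\tag{3.5}$$
Since $\mu=\kappa\nu+G$,
$$\operatorname{Re}\big((\mu+k\nu)\bar\mu\big)=\sqrt3\,\kappa^2|\nu|^2+\operatorname{Re}\big(G(\bar\mu+\sqrt3\,\kappa\bar\nu)\big).$$
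Add $\kappa^2$ times (3.5) to (3.4) and take real parts. The terms $|\nu|^2$ cancel. After an integration by parts we obtain (3.1), with
$$I=\operatorname{Re}\int\Big(\varphi(|x|^2-\kappa^2|y|^2)+(G_1-U)\bar x+(\sqrt3\,\kappa G_{\bar1}+\kappa^2V)\bar y\Big).$$

In type I we have $G_1=\sigma(2|F|^2x+F^2\bar y)$ and $G_{\bar1}=\sigma(2|F|^2y+F^2\bar x)$. Hence
$$I=\sigma\int\Big(3|Fx|^2+(3+\sqrt3)\operatorname{Re}(\bar F^2xy)+\sqrt3(2\kappa+\kappa^2)|Fy|^2\Big).$$
In type II we have $G_1=r(x+\bar y)$ and $G_{\bar1}=r(y+\bar x)$. Hence
$$I=r\int\Big(|x|^2+(3+\sqrt3)\operatorname{Re}(xy)+(\sqrt3\,\kappa+k\kappa^2)|y|^2\Big).$$
In both formulas the last coefficient exceeds $37$, while $(3+\sqrt3)^2<23$. So both quadratic forms are positive definite.

The first inequality in (3.2) follows from $2\kappa|x||y|\le v^2$. The second follows from
$$\|G\|^2=\operatorname{Re}\int G(\bar\mu-\kappa\bar\nu)=\operatorname{Re}\int(\kappa G_{\bar1}\bar y-G_1\bar x).$$

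Finally, (3.1) bounds $\|x_1\|^2$, $\|y_{\bar1}\|^2$ and $I$ by a multiple of $\int(|R|+|A|)v^2$. Equation (3.5) does the same for $\|\nu\|^2$, because $V\bar y-\varphi|y|^2\ge0$ in each type. Together with $\mu=\kappa\nu+G$, this gives (3.3). ∎

In particular, **a contact form with $R>2|A|$ is unobstructed.**

**Lemma 3.2.** *The closed complex one-forms with $\mu=\kappa\nu$ form a space of dimension at least $b_1(M)$.*

*Proof.* For $\alpha=dF$ we have
$$\mu-\kappa\nu=\mathcal LF:=-\tfrac k2(\Delta-i\sqrt3\,T)F.$$
The operator $\mathcal L:W^{2,2}\to L^2$ is formally self-adjoint and Fredholm of index zero. The closed forms with $x,y\in W^{1,2}$ form the space $H^1(M;\mathbb C)\oplus(W^{2,2}/\mathbb C)$. On this space $\alpha\mapsto\mu-\kappa\nu$ therefore has index $b_1-1$. Its range is orthogonal to the constants, so its kernel has dimension at least $b_1$. The kernel consists of smooth forms, by hypoellipticity. ∎

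The nonzero forms in Lemma 3.2 are exactly the critical forms of type 0.

## 4. The topology of unobstructed manifolds

The following proposition implies Theorem B.

**Proposition 4.1.** *If $M$ has an unobstructed contact form, then the conclusions of Theorem B hold.*

By geometrization and the work of Agol and Wise, a closed three-manifold with infinite fundamental group has a finite cover with $b_1>0$; see [Ag, AFW]. Lemma 3.2 therefore shows that $\pi_1(M)$ is finite. By Perelman's theorem [MT], $M$ is a spherical space form. In §§4.1 and 4.2 we work on its universal cover $S^3$.

### 4.1. An adiabatic limit

Give $S^3$ the metric $g_\xi+\ell^2\theta^2$, where $g_\xi$ is the Levi metric and $\ell>0$ is constant. Put $\varepsilon=k/(2\ell^2)$. Let $L$ carry the connection $d+ia$. On pairs $\Phi=(F,\beta)$ consisting of a section and an $L$-valued $(0,1)$-form, define
$$D_a\Phi=\Big(-\tfrac i\ell F_0-\sqrt2\,\beta_1,\ \ \sqrt2\,F_{\bar1}+\tfrac i\ell\beta_0+\tfrac{2\ell}k\beta\Big).$$
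This operator is self-adjoint and of Dirac type on a rank two bundle. It is therefore a spin$^c$ Dirac operator plus a real function. For $r\in\mathbb R$, consider the equations
$$D_a\Phi=0,\qquad\begin{pmatrix}\varphi+r&-\sqrt2\,\bar\eta/\ell\\-\sqrt2\,\eta/\ell&-\varphi-r\end{pmatrix}=2\Phi\Phi^*-|\Phi|^2\,\mathrm{Id}.$$
For $r=0$, the matrix on the left is the contribution of the curvature of $L$ to the Weitzenböck formula for $D_a^2$. So these are the Seiberg–Witten equations, perturbed by a real function and an exact two-form. With $\beta=-kb/(\sqrt2\,\ell)$ they read
$$iF_0=kb_1,\quad F_{\bar1}=b+i\varepsilon b_0,\quad\varphi=|F|^2-k\varepsilon|b|^2-r,\quad\eta=k\bar Fb.\tag{4.1}$$
The reducible solution is $a=-r\theta$, $\Phi=0$. For $r>0$ there is also the solution $(a,F,b)=(0,\sqrt r,0)$.

**Lemma 4.2.** *For all sufficiently small $\varepsilon$, the following hold.*

*(a) If $-\varepsilon\le r<0$, every solution of (4.1) has $\Phi=0$.*

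*(b) The kernel of $D_0$ is spanned by $\psi=(1,0)$.*

*(c) For every $r>0$, the solution $(0,\sqrt r,0)$ is nondegenerate modulo gauge.*

*Proof.* In cases (a) and (b), take a solution and put $\alpha=d^LF$. In case (c), write a solution of the linearized equations as $(a,\sqrt rF,\sqrt r\,b)$. Put $\alpha=dF+ia$ and $f=\operatorname{Re}F$, and use the trivial connection; then $G=2rf$ and $V=\bar U=krb$. In all three cases,
$$i\alpha_0=kb_1,\qquad y=b+i\varepsilon b_0.$$
Put $t=\|b\|$. The constants below are independent of $\varepsilon$ and $r$.

*Estimates.* The definition of $V$ gives $ib_0-\varepsilon b_{00}=kb_{1\bar1}+\bar Bx-V$. Pair this with $b$, and use (2.1) to rewrite $\int ib_0\bar b$. We get
$$\int\big(|b_{\bar1}|^2+\sqrt3|b_1|^2+\varepsilon|b_0|^2+V\bar b-\varphi|b|^2\big)=\int\big(\bar Bx\bar b-R|b|^2\big).$$
Hence
$$X:=\int\big(|\nabla b|^2+\varepsilon|b_0|^2+Z\big)\le C(t\|x\|+t^2),$$
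where $Z=|Fb|^2+\varepsilon|b|^4$ in case (a), $Z=0$ in case (b), and $Z=r|b|^2$ in case (c).

Next pair $\mu-\nu=kb_1+G$ with $F$ in cases (a) and (b), and with $2f$ in case (c). This gives, respectively,
$$\|x\|^2+\int\varphi|F|^2=\|y\|^2+k\operatorname{Re}\int b\bar y,$$
$$\|x\|^2+4r\|f\|^2=\|y\|^2+k\operatorname{Re}\int b(x+\bar y).$$
Thus $\|x\|^2\le C(t^2+\varepsilon X)$. It follows that
$$X+\|\alpha\|^2\le Ct^2,\qquad\|y-b\|\le C\sqrt\varepsilon\,t.\tag{4.2}$$
In addition, $\int(|F|^4+|r||F|^2)\le Ct^2$ in case (a), and $r\|f\|^2\le Ct^2$ in case (c).

If $t=0$, these estimates give $\Phi=0$ in case (a), $F$ constant in case (b), and $\alpha=0=f$ in case (c). The last condition says that the variation is a gauge variation. So if the lemma fails, there are solutions with $t>0$ along a sequence $\varepsilon\to0$. We extract a critical form from them, passing to subsequences freely.

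*Cases (b) and (c).* By (4.2), $b/t$ converges in $L^2$ to a limit of norm one. Also $\alpha/t$ converges weakly to a form with $y=\lim b/t$ and $i\alpha_0=k\nu$. In case (c), the bound $X\le Ct^2$ shows that $r$ is bounded. The limit has type II if $\lim r>0$. In the remaining cases it has type 0.

*Case (a).* We have
$$t^2=\int(F_{\bar1}-i\varepsilon b_0)\bar b\le C\|F\|t+C\sqrt\varepsilon\,t^2,\qquad\|F\|\le C\sqrt t.$$
So $t$ is bounded. The curvature has $L^2$ norm at most $C(t+|r|)$. In Coulomb gauge, the same bound holds for $\|a\|_{H^1}$. By Kato's inequality $b/t$ is bounded in $L^4$. It is therefore bounded in $W^{1,2}$ and converges in $L^2$.

If $t\to0$, then $a\to0$ in $H^1$ and
$$\|d^L\alpha\|_{L^1}\le C(t+|r|)\|F\|=o(t).$$
So $\alpha/t$ converges weakly to a nonzero form of type 0. If $t$ has a positive limit, then $F$ is bounded in $H^1$. We can then pass to the limit in (4.1), and we obtain a nonzero form of type I with $\sigma=1$.

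*Regularity.* In type 0, smoothness follows from the hypoellipticity of $\mathcal L$. In type II, write the limit as $dF+ia$ with $a$ real and coclosed. If $da\in H^s$, then $a\in H^{s+1}$ and $\mathcal LF\in H^s$. So $F\in H^{s+1}$ and $\nabla F\in H^{s+1/2}$, and the equations give $da\in H^{s+1/2}$. We start at $s=0$ and iterate.

In type I we have $F\in L^6$ and $y\in L^4$. Hence $da\in L^{12/5}$, the first derivatives of $a$ lie in $L^{12/5}$, and $a\in L^{12}$. The equation $iF_0=kF_{\bar11}$ is then a perturbation of $\mathcal LF=0$ with subcritical coefficients. The $L^p$ theory gives $F\in W^{2,12/5}\subset L^\infty$, then $da\in L^6$, then $F\in W^{2,6}$. Now $a$, $F$ and $\nabla F$ are bounded, and the same iteration applies.

Thus the limit is a critical form, which is a contradiction. ∎

### 4.2. The homotopy class of the lift

We use the wall-crossing formula of Chen [Ch, §§1.1–1.3]; see also [Lim].

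> On a homology three-sphere, perturb the Seiberg–Witten equations by a real function in the Dirac operator and by an exact two-form. Take two such systems, for any two metrics, whose Dirac operators at the reducible solution are invertible. Their signed counts of irreducible solutions differ, up to sign, by the complex spectral flow between these two operators.

All spectral flows below are independent of the path, because the space of metrics and zeroth order terms is contractible.

Fix $\varepsilon$ as in Lemma 4.2, and put $D=D_0$. For small $r<0$, the Dirac operator at the reducible solution is $D+|r|\ell^{-1}\operatorname{diag}(1,-1)$. By (b) it is invertible, and its spectral flow to $D+\delta$ vanishes for small $\delta>0$. By (a) there are no irreducible solutions.

The standard sphere is also unobstructed, so it provides data $D',\psi'$ with the same properties. Identify the two spheres by a diffeomorphism preserving the contact orientations. Wall-crossing gives
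$$\operatorname{sf}(D+\delta,\ D'+\delta)=0.\tag{4.3}$$

On pairs $(a,u)$ of an imaginary one-form and an imaginary function, put
$$\mathcal T(a,u)=(*da-du,\ -d^*a),\qquad C_\psi(a,u)=a\cdot\psi+u\psi.$$
Up to a fixed rescaling of the spinor, the extended Hessian at $(0,s\psi)$ is the real self-adjoint operator
$$\mathcal K_s(D,\psi)=\begin{pmatrix}D&sC_\psi\\sC_\psi^*&\mathcal T\end{pmatrix}.$$

*Large $s$.* For any unit spinor $\psi$, the map $C_\psi$ is an isometry and $DC_\psi+C_\psi\mathcal T$ has order zero. Hence $\mathcal K_s^2\ge s^2-Cs$. So $\mathcal K_s$ is invertible for large $s$, uniformly in compact families of data and of zeroth order perturbations.

We may therefore deform the primed metric and operator to the unprimed ones. Then $C_{\psi'}C_\psi^{-1}$ is right multiplication by a map $q:S^3\to Sp(1)$, whose degree vanishes exactly when $\psi$ and $\psi'$ are homotopic. This map conjugates $\mathcal K_s(D,\psi)$ to $\mathcal K_s(D,\psi')$, up to a zeroth order term independent of $s$. The index theorem on $S^1\times S^3$ gives, for large $s$,
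$$\operatorname{sf}\big(\mathcal K_s(D,\psi),\ \mathcal K_s(D',\psi')\big)=\pm\deg q.\tag{4.4}$$
This is the index computation of [KM].

*Small $s$.* By (c), $\mathcal K_s(D,\psi)$ is invertible for every $s>0$. The kernel of $\mathcal K_0$ is spanned over $\mathbb R$ by $\psi$, $i\psi$ and the constant function $i$. The last two span an invariant plane, on which the eigenvalues are $\pm s$. The third small eigenvalue is
$$-s^2\,\frac{\langle\mathcal T^{-1}C_\psi^*\psi,\ C_\psi^*\psi\rangle}{\|\psi\|^2}+o(s^2).$$
Here $C_\psi^*\psi=(\pm i\ell\theta,0)$ is an eigenvector of $\mathcal T$. Its eigenvalue is nonzero, with a sign that depends only on the orientation convention.

Consequently the spectral flow from $\mathcal K_0+\delta$ to $\mathcal K_s$ is the same for the primed and unprimed data. The flow between the two operators $\mathcal K_0+\delta$ vanishes, by (4.3) and because $\ker\mathcal T$ does not depend on the metric. So (4.4) gives $\deg q=0$.

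The plane fields determined by $\psi$ and $\psi'$ are the two contact structures. Therefore the lift of $\xi$ is homotopic to $\xi_{\rm std}$.

### 4.3. The contact structure

Assume now that $\xi$ is tight. Gompf's invariant [Go] of an oriented plane field is $d_3=\frac14(c_1^2-3\operatorname{sign}-2\chi)$, computed on an almost complex filling. On a rational homology sphere, the difference of $d_3$ for two plane fields is, up to sign, the linking number of the link where they agree and the link where they are opposite [Les]. So this difference lies in $|H_1|^{-1}\mathbb Z$, and it is multiplied by the degree on passing to a finite cover.

Write $M=S^3/\Gamma$. After conjugation in $O(4)$ we may assume $\Gamma\subset U(2)$. Suppose that $\xi_{\rm std}$ and $\xi$ induce opposite orientations. In the orientation of $\xi$, their lifts have $d_3=\frac12$ and $d_3=-\frac12$, by §4.2. Hence $|\Gamma|^{-1}\in|H_1(M)|^{-1}\mathbb Z$. This forces $\Gamma$ to be abelian, hence cyclic, and then $\Gamma$ is conjugate into $U(2)$ within $SO(4)$. So we may assume that the orientations agree. Then §4.2 gives
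$$d_3(\xi)=d_3(\xi_{\rm std}).\tag{4.5}$$

If $\Gamma$ is trivial, we are done by [El]. Otherwise the minimal resolution of $\mathbb C^2/\Gamma$ is a plumbing of spheres with self-intersections $-n_i\le-2$. Its graph is linear, or star-shaped with three legs.

Every tight contact structure on the boundary is isotopic to a structure $\xi_\rho$ obtained by Legendrian surgery on the plumbing diagram, with rotation numbers $|\rho_i|\le n_i-2$. This is due to Giroux and Honda [Gi, Ho] for lens spaces, and to Wu [Wu] for central weight at most $-3$. For central weight $-2$ it is due to Ghiggini [Gh], whose theorem applies because spherical space forms are L-spaces. The vector $\rho$ is the first Chern class of the Stein filling, and it is an invariant of $\xi_\rho$ [LM]. So reversing the coorientation sends $\xi_\rho$ to $\xi_{-\rho}$.

Let $E$ be the intersection matrix, and put $\rho^0=(n_i-2)_i$. By adjunction on the resolution,
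$$4\big(d_3(\xi_\rho)-d_3(\xi_{\rm std})\big)=\rho^{\top}E^{-1}\rho-(\rho^0)^{\top}E^{-1}\rho^0.$$
All entries of $-E^{-1}$ are positive. So the right side vanishes only for $\rho=\pm\rho^0$. By (4.5), both $\xi$ and $\xi_{\rm std}$ are among the structures $\xi_{\pm\rho^0}$. They are therefore isotopic up to coorientation, which complex conjugation reverses. This proves Proposition 4.1 and Theorem B. ∎

## 5. From total $Q'$-curvature to a good contact form

In Sections 5 and 6, $M$ is embeddable, $Y>0$ and $\mathcal Q'\ge0$. Fix a background form $\theta$ with $R>0$, and put
$$K_u=R_u-2|B_u|.$$
Takeuchi's theorem on the nonnegativity of the CR Paneitz operator [Tk] implies that $\int(R_u^2-4|B_u|^2)\ge\mathcal Q'$ for all smooth $u$; see [CY, Lemma 2.4]. Equivalently,
$$2\int R_uK_u\ \ge\ \mathcal Q'+\|K_u\|^2.\tag{5.1}$$
By density this holds for all $u\in W^{2,2}$. Apart from tightness, it is the only consequence of embeddability that we use.

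By (2.3),
$$K_u=\min_{|\zeta|=1}\Big[R-2\operatorname{Re}(\zeta B)-2\Delta u+2\operatorname{Re}(\zeta u_{11})-2\big(|u_1|^2+\operatorname{Re}(\zeta u_1^2)\big)\Big].$$
The last parenthesis is a nonnegative quadratic form in $\nabla u$. So $K_u$, like $R_u$, is pointwise concave in $u$. The same formula shows that if $0\le\chi'\le1$ and $\chi''\le0$, then
$$K_{\chi(u)}\ge\chi'(u)K_u+(1-\chi'(u))K_0-\chi''(u)|\nabla u|^2.\tag{5.2}$$

The Green function of $-4\Delta+R$ has a positive lower bound. Hence $\min e^{u/2}\ge c\int Re^{u/2}$ whenever $R_u\ge0$. In particular,
$$R_u\ge0\ \text{ and }\ \min u=0\quad\Longrightarrow\quad\int e^{u/2}\le C.\tag{5.3}$$

**Lemma 5.1.** *Let $0\le m\in L^2$ be nonzero.*

*(a) There are smooth $m_j>0$ converging to $m$ in $L^2$, constants $t_j\to t>0$, and smooth $u_j$ with $R_{u_j}=t_jm_j$.*

*(b) There is $u\in W^{2,2}$ with $R_u=tm$.*

*Proof.* (a) Choose the $m_j$. Let $t_j$ be the first eigenvalue of $-4\Delta+R$ with weight $m_j$, and let $e^{u_j/2}$ be its eigenfunction, normalized by $\min u_j=0$. Integrating (2.3) gives $t_j\int m_j\le\int R$. The Sobolev inequality gives $t_j\|m_j\|\ge c$. Pass to a subsequence.

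(b) Fix a small $\tau>0$. Write $t_jm_j=m_j'+m_j''$, with $m_j'$ uniformly bounded and $\|m_j''\|\le\tau$. By the contraction principle there is $z_j$ with
$$-2\Delta z_j-|\nabla z_j|^2+z_j=m_j'',\qquad\|z_j\|_{W^{2,2}}\le C\tau.$$
The function $\omega=e^{(u_j-z_j)/2}$ lies in $W^{2,3/2}$ and satisfies
$$-4\Delta\omega-4\nabla z_j\cdot\nabla\omega=(m_j'-R+z_j)\omega.$$
Since $\|\nabla z_j\|_4$ is small, the operator $1-4\Delta-4\nabla z_j\cdot\nabla$ is uniformly invertible from $W^{2,p}$ to $L^p$ for $p=3/2$ and $p=3$. Hence $\omega\in W^{2,3}\subset L^\infty$, and
$$\|\omega\|_{W^{2,3}}\le C\|\omega\|_6\le C\|\omega\|_\infty^{11/12}\Big(\int\omega^{1/2}\Big)^{1/6}.$$
The last integral is bounded, by (5.3). So $\omega$ is bounded in $W^{2,3}$. Also $\omega^{-1}\le e^{z_j/2}$ is bounded in every $L^p$, $p<\infty$. Therefore $u_j=z_j+2\log\omega$ is bounded in $W^{2,2}$, and a weak limit $u$ satisfies $R_u=tm$. ∎

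**Lemma 5.2.** *There are smooth $u$ with $R_u>0$ for which $\|(K_u)_-\|$ is arbitrarily small.*

*Proof.* Let $\mathcal C$ be the set of $f\in L^2$ such that $f\le K_u$ for some smooth $u$ with $R_u>0$. By concavity, $\mathcal C$ is convex. Suppose that $0$ is not in its closure. Then there is $m\in L^2$ with $\int mf\le-1$ on $\mathcal C$, and necessarily $m\ge0$.

Take $u_j$ from Lemma 5.1(a). By (5.1), $\int m_jK_{u_j}\ge0$ and $\|K_{u_j}\|\le2\|R_{u_j}\|\le C$. So $\liminf\int mK_{u_j}\ge0$, a contradiction. ∎

Call $m\in L^2$ a *barrier* if $m\ge0$, $m\ne0$, and $\int mK_u\le0$ for every smooth $u$.

**Proposition 5.3.** *If $M$ has no unobstructed contact form, then it has a barrier.*

*Proof.* For every smooth $z$, the form $e^z\theta$ has a critical form on some finite cover $\pi$. Put $w=e^{z/2}(\pi_*v^2)^{1/2}$, where $\pi_*$ sums over fibres, and normalize $\|w\|=1$. By (3.2), (3.3) and Kato's inequality,
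$$\int K_zw^2\le0,\qquad\int|\nabla w-\tfrac12w\nabla z|^2\le N\int(|R_z|+|B_z|)w^2.\tag{5.4}$$

**Claim.** There are $c,C>0$ such that, for every smooth $u^*$ and every $\lambda>0$, some $w\ge0$ with $\|w\|=1$ satisfies
$$c\|\nabla w\|^2+\lambda\int K_{u^*}w^2\le C.\tag{5.5}$$

To prove the claim, let $\delta>0$ be small, depending on $u^*$ and $\lambda$. By Lemma 5.2, choose $u$ with $R_u>0$, $\min u=0$ and $\|(K_u)_-\|\le\delta^2$. By (5.3), $\|u\|_4\le C$. Put
$$q=\frac{1-e^{-\delta u}}\delta,\qquad z=(1-\lambda\delta)q+\lambda\delta u^*.$$
By (5.2) and concavity,
$$K_z\ge\delta\big(\tfrac12|\nabla q|^2-P+\lambda K_{u^*}\big),\qquad P=Cu+\delta^{-1}(K_u)_-.\tag{5.6}$$
In particular, $\|(K_z)_-\|\to0$ as $\delta\to0$.

Let $w$ satisfy (5.4) for this $z$. We have
$$|R_z|+|B_z|\le\tfrac32R_z+\tfrac52(K_z)_-,\qquad\int R_zw^2\le\int Rw^2+4\int w\nabla w\cdot\nabla z.$$
For small $\delta$, the second inequality in (5.4) and the Sobolev inequality therefore give
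$$\|\nabla w\|^2\le C(1+\|w\nabla z\|^2)\le C(1+\|w\nabla q\|^2).$$
The first inequality in (5.4), together with (5.6), gives
$$\tfrac12\|w\nabla q\|^2+\lambda\int K_{u^*}w^2\le\int Pw^2\le C\|w\|_4+\delta\|w\|_4^2.$$
The constants in these two estimates do not depend on $u^*$ or $\lambda$. Combining them with the Sobolev inequality proves (5.5).

Now consider the convex set of $m\ge0$ with $\int m=1$ and $\sqrt m\in W^{1,2}$. On it define the convex functionals
$$J_{\lambda,u}(m)=c\|\nabla\sqrt m\|^2+\lambda\int K_um.$$
Their sublevel sets are compact in $L^1$. By the concavity of $K_u$, any finite convex combination of them is bounded above by a single $J_{\lambda,u^*}$. By the claim, its infimum is at most $C$.

The minimax theorem then shows that the sets $\{J_{\lambda,u}\le C+1\}$ have the finite intersection property. So they have a common point $m$. It lies in $L^2$, by the Sobolev inequality. Letting $\lambda\to\infty$ shows that $m$ is a barrier. ∎

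If $m$ is a barrier and $R_u=tm$ as in Lemma 5.1(b), then $\int R_uK_u\le0$. So (5.1) gives the following.

**Corollary 5.4.** *If $m$ is a barrier, then $\mathcal Q'=0$, and there are $u\in W^{2,2}$ and $t>0$ with $R_u=2|B_u|=tm$.*

At this point Theorem A is proved when $\mathcal Q'>0$ and $Y>0$.

## 6. The borderline case

Assume that $M$ has no unobstructed contact form. We show that $M$ is a quotient of the cylinder.

### 6.1. The equality equations

Let $u\in W^{2,2}(M)$ be any function with $K_u=0$. One exists, by Section 5. We work on a finite regular cover $\pi:M'\to M$. In §§6.1 and 6.3, all derivatives and the symbols $R,B$ refer to $\hat\theta=e^u\theta$, and are defined by (2.3) and (2.4).

By (2.2), a horizontal form $(x,y)$ extends to a closed one-form exactly when
$$x_{1\bar1}=(2\mu-\nu)_1+Rx-By,\qquad y_{\bar11}=(2\nu-\mu)_{\bar1}+Ry-\bar Bx.\tag{6.1}$$
This is the vanishing of Rumin's second order operator [Ru]. The weak form of (6.1) does not depend on the contact form. Indeed, it pairs $d\alpha$ with a test form, where $\alpha$ is the unique extension with $d\alpha|_\xi=0$. The weak form is also continuous in $u\in W^{2,2}$, and in the $W^{1,2}$ norms of $x$, $y$ and the test form. So it remains valid for $\hat\theta$.

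Let $\mathcal H_u$ be the space of closed complex forms on $M'$ with $x,y\in W^{1,2}$ and $\mu=\kappa\nu$. The operator defining it is a compact perturbation of the one in Lemma 3.2, and its range is orthogonal to $e^u$. Hence $\dim_{\mathbb C}\mathcal H_u\ge b_1(M')$.

For $\alpha\in\mathcal H_u$, testing (6.1) against $x$ and $y$ gives (3.1) with $I=0$. Since $R=2|B|$, the integrand is nonnegative. With $z=\kappa y$, we conclude that
$$x_1=z_{\bar1}=0,\qquad x_{\bar1}=z_1=\mu,\qquad Rx=2Bz,\qquad Rz=2\bar Bx.$$
Substituting in (6.1) gives $2\mu_1=-Rx$ and $2\mu_{\bar1}=-Rz$.

This system is invariant under $(x,z,\mu)\mapsto(\bar z,\bar x,\bar\mu)$. So $\mathcal H_u$ embeds in the complexification of the real vector space $\mathcal S_u$ of $(1,0)$-forms $\gamma\in W^{1,2}$ such that
$$\gamma_1=0,\qquad h:=\gamma_{\bar1}\text{ is real},\qquad2h_1=-R\gamma,\qquad2B\bar\gamma=R\gamma.\tag{6.2}$$

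**Lemma 6.1.** *We have $\dim_{\mathbb C}\mathcal H_u=\dim_{\mathbb R}\mathcal S_u=b_1(M')$. The space $\mathcal S_u$ is the same for all $u$ with $K_u=0$. If $0\ne\gamma\in\mathcal S_u$, then $\pi_*|\gamma|^2_\theta$ is a barrier.*

*Proof.* Let $\gamma\in\mathcal S_u$. The real horizontal form $(x,y)=(i\gamma,-i\bar\gamma)$ satisfies (6.1), because
$$3ih_1+iR\gamma+iB\bar\gamma=0.$$
So it extends to a closed form $\alpha_\gamma$. Moreover,
$$\operatorname{Re}(|x|^2x)_{\bar1}=\operatorname{Re}(2ih|\gamma|^2)=0.$$
This is the Euler–Lagrange equation of the strictly convex, CR invariant functional $\int|x|^4$. Thus $\alpha_\gamma$ is the unique minimizer of that functional in its cohomology class.

It follows that $\gamma\mapsto[\alpha_\gamma]$ is injective. Since $\dim\mathcal S_u\ge\dim\mathcal H_u\ge b_1(M')$, it is bijective. So $\mathcal S_u$ corresponds to the set of all such minimizers, which does not depend on $u$.

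Finally, let $u'=u+z$ be smooth. By (2.3), (2.4) and (6.2), in the background frame,
$$\begin{aligned}|\gamma|^2K_{u'}&\le|\gamma|^2R_{u'}-2\operatorname{Re}(B_{u'}\bar\gamma^2)\\&\le-2|\gamma|^2\Delta z+2\operatorname{Re}(z_{11}\bar\gamma^2)\\&=-4\operatorname{Re}(|\gamma|^2z_1)_{\bar1}+2\operatorname{Re}(z_1\bar\gamma^2)_1.\end{aligned}$$
The last line is the divergence of a $W^{1,1}$ field. Its integral vanishes, so $\pi_*|\gamma|^2_\theta$ is a barrier. ∎

### 6.2. The fundamental group is infinite

Suppose instead that $\pi_1(M)$ is finite, and take $M'=S^3$. Then $\mathcal H_u=0$, by Lemma 6.1. Choose smooth $u_j\to u$ in $W^{2,2}(M)$. Each $\theta_j=e^{u_j}\theta$ has a critical form $\alpha^j$ on $S^3$. We show that these forms have a nonzero limit in $\mathcal H_u$.

For now, take norms with respect to $\theta_j$, and normalize $\|v\|_4=1$. Since $\|K_{u_j}\|\to0$, Proposition 3.1 gives
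$$I\to0,\qquad\|G\|\to0,\qquad\|\nabla x\|+\|\nabla y\|\le C.$$

Put $w_j=e^{u_j/2}v$. In the background form, $\|w_j\|_4=1$. As in (5.4), $\|\nabla w_j\|^2\le\int P_jw_j^2$ for functions $P_j$ that converge in $L^2$. If $w_j\to0$ in $L^2$, then $w_j^2\rightharpoonup0$ in $L^2$, so $w_j\to0$ in $W^{1,2}$. This contradicts $\|w_j\|_4=1$. Hence a subsequence of $w_j$ converges in $L^3$ to a nonzero limit, and $\|v\|\ge c$.

In type II it follows that $r\to0$, so $U,V\to0$ in $L^2$. In type I,
$$c\le\|v\|^2=-\operatorname{Re}\int\bar F(\mu+\kappa^2\nu)\le C\|F\|_6,\qquad\sigma\|F\|_6^3=\|G\|\to0.$$
So $\varphi\to0$ in $L^3$, $\eta\to0$ in $L^{12/5}$, and $U,V\to0$ in $L^{12/7}$.

Now pass to the background frame. This introduces powers of $e^{u_j}$, which are bounded in every $L^p$, $p<\infty$. It also introduces a factor $\nabla u_j$, bounded in $L^4$, which multiplies only $\varphi$ and $G$. So in every type the curvature of $L$ tends to zero in $L^{3/2}$, and $d^L\alpha^j\to0$ in $L^1$. In Coulomb gauge, the connection forms tend to zero in $L^3$.

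The forms $\alpha^j$ are bounded in $L^2$. Their horizontal components are bounded in $L^4$, with horizontal covariant derivatives bounded in $L^2$. So along a subsequence these components converge strongly in $L^2$, and $\alpha^j$ converges weakly. The limit is nonzero and closed, with $x,y\in W^{1,2}$. It satisfies $\mu=\kappa\nu$ for $\hat\theta$, because $G\to0$. This contradicts $\mathcal H_u=0$.

### 6.3. Rigidity

Since $\pi_1(M)$ is infinite, we may choose $M'$ with $b_1(M')>0$. Take a nonzero $\gamma\in\mathcal S_u$. Let $\gamma^i$ be its translates under the deck group, with corresponding functions $h^i$. By Lemma 6.1 and Corollary 5.4, we may choose $u$ so that, in addition to (6.2),
$$R=tS,\qquad S=\sum_i|\gamma^i|^2,\qquad t>0.$$

The quantities $\gamma^i$ and $h^i$ are absolutely continuous along almost every integral curve of a smooth horizontal vector field. This justifies the differentiations below. A function of this kind with zero horizontal derivative is constant.

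Put $H=\sum(h^i)^2$. By (6.2), $S_1=\sum h^i\gamma^i$ and $H_1=-RS_1$. So $H+tS^2/2$ is a positive constant. In particular, $S+H$ has a positive lower bound.

Where $R>0$, the last equation of (6.2) shows that $\gamma^i\bar\gamma^j$ is real. Where $R=0$, all the $\gamma^i$ vanish. Differentiating $\gamma^i\bar\gamma^j=\gamma^j\bar\gamma^i$ gives $\gamma^ih^j=\gamma^jh^i$. So at almost every point there is a real unit vector $(c_i)$ and a pair $(\gamma^*,h^*)$ with $(\gamma^i,h^i)=c_i(\gamma^*,h^*)$. Then
$$\gamma^i\bar\gamma^j+h^ih^j=c_ic_j(S+H),$$
$$(\gamma^i\bar\gamma^j+h^ih^j)_1=c_ic_j(1-R)\gamma^*h^*=c_ic_j(S+H)_1.$$
Hence each $c_ic_j$ is constant, and $S$ is a constant multiple of $|\gamma|^2$. After rescaling $\gamma$, we have
$$R=2|\gamma|^2,\qquad B=\gamma^2.$$

Locally write $\alpha_\gamma=df$, so that $f_1=i\gamma$. Then $f_{11}=0$ and $\Delta f=0$. By (2.3), both contact forms $e^{\pm f}\hat\theta$ have zero curvature and zero torsion. In particular, the functions $e^{(u\pm f)/2}$ lie in the kernel of the background CR Yamabe operator. They are therefore smooth and positive. So $u$ and $f$ are smooth. Since $S+H>0$, the function $f$ is not constant on any open set.

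A contact form with zero curvature and torsion is locally isomorphic to $\theta_{\mathbb H}$. Choose a chart in which $e^f\hat\theta=\theta_{\mathbb H}$. Then $e^{-2f}\theta_{\mathbb H}$ is the pullback of $\theta_{\mathbb H}$ by a local CR map. By the CR Liouville theorem, this map lies in $PU(2,1)$. It does not fix $\infty$, because $f$ is not constant. After a translation we therefore have $e^{-2f}=c^2\varrho^{-4}$, that is,
$$\hat\theta=c\,\theta_{\mathbb H}/\varrho^2.$$

A transition map between two such charts extends to an element of $PU(2,1)$ that preserves $\theta_{\mathbb H}/\varrho^2$ up to a constant. It must preserve $\{0,\infty\}$, so it is an automorphism of the cylinder. We thus obtain a developing map from the universal cover of $M$ to the cylinder. After a constant rescaling, it is a local isometry of Webster metrics. Its domain is complete, so it is a covering map. The cylinder is simply connected, so it is an isomorphism. Hence $M$ is a compact quotient of the cylinder.

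## 7. Proof of Theorem A

Suppose $Y=0$. Applying [CY, Lemma 2.4] to a contact form with $R=0$ gives $\mathcal Q'\le0$. So $\mathcal Q'=0$, and conclusion 3 is [CY, Theorem 1.3].

Suppose $Y>0$. Since $M$ is embeddable, $\xi$ is tight, by the theorem of Gromov and Eliashberg; see [CY, §1]. If $M$ has an unobstructed contact form, Proposition 4.1 gives conclusion 1. If it has none, Proposition 5.3 and Corollary 5.4 give $\mathcal Q'=0$, and Section 6 gives conclusion 2.

The three cases are distinguished by their fundamental groups. ∎
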